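\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}
\usepackage{a4wide}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\F}{{\mathbb F}}
\newcommand{\U}{{\mathbb U}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fsl}{{\mathfrak{sl}}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tr}{Tr}
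\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\cores}{cor}

\begin{document}
\title[Galois cohomology of surfaces is Koszul]{Galois cohomology of surfaces in positive characteristic is Koszul}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Positselski's Koszulity conjecture, at every prime $p$ different from the characteristic, for the function field of any surface over an algebraically closed field of positive characteristic. More generally, if a field $F$ contains the algebraic closure of a finite field and $H^3(F,\F_p)=0$, then $H^\bullet(F,\F_p)$ is universally Koszul. It follows that the graded group algebra of the maximal pro-$p$ Galois group of $F$ is the quadratic dual of its cohomology, and that cup products decide which leading terms occur in its unipotent representations. The proof combines the Frobenius map with a study of the groups generated by two non-split tori.
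\end{abstract}
\maketitle

\section{Introduction}
Let $F$ be a field containing a primitive $p$th root of unity, and let $G_F(p)$ be the Galois group of its maximal $p$-extension. The norm residue theorem \cite{MS,Vo} describes the cohomology algebra of $G_F(p)$ in terms of the arithmetic of $F$. One would like to know how much this algebra says about the Galois $p$-extensions of $F$ themselves.

One approach is through unipotent representations, which correspond to defining systems of Massey products \cite{Dw}. In this way J.~Min\'a\v{c} and N.~D.~T\^an \cite{MT} counted the Galois $\U_4(\F_p)$-extensions of a local field. They also showed that for a Demushkin group, cup products are the only obstruction to prescribing the near-diagonal of a unipotent representation, and they raised the corresponding question for all fields \cite[Question 4.2]{MT}. The answer is negative \cite{GMT,MSc}. The weaker Massey vanishing conjecture holds for number fields \cite{HW}, but counterexamples to it at odd primes have recently been announced \cite{Cx}.

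A second approach asks only for the associated graded object. The Koszulity conjecture of L.~Positselski \cite{Po}, which goes back to his work with A.~Vishik \cite{PV}, states that $H^\bullet(F,\F_p)$ is a Koszul algebra. It implies that the cup product determines the graded group algebra of $G_F(p)$. Positselski proved it for local and global fields. It is also known for finitely generated mild groups \cite{MPQT2}, and for groups of elementary type \cite{MPQT1}, whose cohomology is even universally Koszul \cite{MPPT}. By P.~Pstr\k{a}gowski's recent proof of the elementary type conjecture \cite{Ps}, the last result covers all fields for which $G_F(p)$ is finitely generated. The function field of a surface lies outside these results. Its group $G_F(p)$ is not finitely generated, and each curve on the surface contributes infinitely many relations.

In this paper we prove the conjecture for function fields of surfaces over algebraically closed fields of positive characteristic. Our main result, Theorem~\ref{thm:main}, is the following.
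\begin{quote}
{\it Let $\ell\neq p$ be primes, and let $F$ be a field containing $\overline{\F}_\ell$ such that $H^3(F,\F_p)=0$. Then $H^\bullet(F,\F_p)$ is universally Koszul.}
\end{quote}
For these fields this also proves Positselski's second module Koszulity conjecture. It identifies the graded group algebra of $G_F(p)$ (Theorem~\ref{thm:dual}), and it gives a positive answer to a block matrix form of the question of Min\'a\v{c} and T\^an (Corollary~\ref{cor:unipotent}). We do not settle the Koszulity conjecture in general. In particular our method does not reach complex surfaces.

The main step concerns a cyclic extension $E/F$ of degree $p$. We need $K_2(E)/p$ to be generated by symbols with one entry in $F$. H.~Bass and J.~Tate \cite{BT} proved this when $F$ has no proper finite extension of degree prime to $p$. Over an arbitrary field it holds for extensions of degree at most $3$, and it can fail in degree $4$ (see \cite{Be}). So the difficulty lies in the primes $p\geq5$, and it comes from the irreducible polynomials $f\in F[t]$ with $2\leq\deg f<p$. In the filtration by degree used in \cite{Mi,BT}, each such $f$ contributes a character of $(F[t]/(f))^\times$. In positive characteristic, Frobenius multiplies a Kummer generator of $E$ by an element of $F$. This produces a second irreducible polynomial of the same degree which contributes the same character. We thus obtain one function on the polynomials of degree less than $\deg f$ which is a character for two different field structures, and we show that it is zero.

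The paper is organized as follows. In Section 2 we prove the vanishing of common characters (Theorem~\ref{thm:tori}). In Section 3 we apply this to cyclic extensions, with no restriction on the cohomological dimension (Theorem~\ref{thm:cyclic}). Section 4 contains the main results. In the last section we translate them into a statement about unipotent representations.

\medskip
\noindent{\bf Notation:} Throughout, $\ell$ and $p$ are distinct primes, $k=\overline{\F}_\ell$, and $F$ is a field containing $k$, with algebraic closure $\bar F$. We write $H^n(F)=H^n(F,\F_p)$. By the norm residue theorem, $H^\bullet(F)\simeq K^M_\bullet(F)/p$, and inflation identifies $H^\bullet(G_F(p),\F_p)$ with $H^\bullet(F)$.

Valuations are written additively. They may have any rank, and may be trivial. For a valuation $v$ of $\bar F$, we denote by $O_v$ the valuation ring of its restriction to $F$, and by $\kappa_v$ the residue field of $O_v$. A bar over an element denotes its reduction. Note that $k\subseteq O_v$, and that $\kappa_v$ is perfect if $F$ is. A polynomial in $O_v[t]$ is {\it primitive} if its reduction is non-zero. For a vector $u$ and a linear form $\lambda$, we write $u\otimes\lambda$ for the endomorphism $g\mapsto\lambda(g)u$.

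\section{Common characters of two tori}
In this section we assume that $F$ is perfect.

\subsection{Separated pairs}
Let $f_1,f_2\in F[t]$ be monic irreducible polynomials of the same degree $d\geq2$, and let $V$ be the space of polynomials of degree less than $d$. For $i=1,2$, we identify $V$ with the field $K_i=F[t]/(f_i)$, and we denote by $m_i(g)\in\End(V)$ the multiplication by $g$ in $K_i$. A {\it common character} is a map $\chi\colon V\setminus\{0\}\to\F_p$ which is a homomorphism both on $K_1^\times$ and on $K_2^\times$.

If $f_1$ and $f_2$ have the same irreducible reduction at some valuation, then the characters of the residue field yield common characters. The next definition excludes this.

\begin{defn}
A valuation $v$ of $\bar F$ is {\it balanced} if, for each non-zero $g\in V$, the value $v(g(\beta))$ is the same for all roots $\beta$ of $f_1f_2$. The pair $(f_1,f_2)$ is {\it separated} if for every balanced $v$ there exists $c\in F^\times$ such that $c^{-d}f_1(ct)$ and $c^{-d}f_2(ct)$ lie in $O_v[t]$ and have distinct irreducible reductions in $\kappa_v[t]$.
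\end{defn}

\begin{thm}
\label{thm:tori}
Assume that $(f_1,f_2)$ is separated. If $\chi$ is a common character which vanishes on $F^\times$, then $d\chi=0$.
\end{thm}

For the rest of this section we fix a separated pair. Let $\Gamma\subseteq\GL(V)$ be the group generated by the two tori $m_1(K_1^\times)$ and $m_2(K_2^\times)$. It contains the scalars. We shall show that $\Gamma$ contains all transvections which are integral over a certain Pr\"ufer domain $A$, and then use these to move $1$ to any $d$th power, up to a scalar.

The construction of $A$ from traces follows an idea familiar from strong approximation \cite{We}, and Lemma~\ref{lem:scalars} adapts the proof of the Artin--Procesi theorem by Capelli identities (see \cite{Row}). The ring $A$ turns out to be a holomorphy ring of the kind studied in \cite{Roq}.

\subsection{Transvections}
Let $\sN$ be the set of endomorphisms of $V$ of rank at most $1$ and trace $0$. Let $\fg\subseteq\fsl(V)$ be the additive group generated by those $X\in\sN$ for which $1+X\in\Gamma$. It is stable under conjugation by $\Gamma$. We write $\Tr$ and $\Nm$ for the trace and norm of the separable extension $K_1/F$.

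\begin{lem}
\label{lem:add}
If $X\in\sN\cap\fg$, then $1+X\in\Gamma$.
\end{lem}
\begin{proof}
We identify $K_1\otimes_FK_1$ with $\End(V)$ by letting the tensor product of $u$ and $\theta$ act as $g\mapsto\Tr(\theta g)u$. The multiplication of $K_1$ then becomes a linear map $\pi\colon\End(V)\to K_1$. For $s\in K_1$ put $X_s(g)=\Tr(sg)\cdot1$. If $X(g)=\Tr(\theta g)u$ with $u\neq0$, then $m_1(u)^{-1}Xm_1(u)=X_{u\theta}$. Hence every $X\in\sN$ is conjugate under $\Gamma$ to $X_{\pi(X)}$, and $\Tr\pi(X)=0$.

Let $\Sigma=\{s\in K_1\mid\Tr s=0,\ 1+X_s\in\Gamma\}$. If $\Tr s=0$ then $X_sX_{s'}=0$ for all $s'$, so $\Sigma$ is an additive group. For $X\in\sN$, we have $1+X\in\Gamma$ if and only if $\pi(X)\in\Sigma$. Therefore $\pi(\fg)\subseteq\Sigma$, and the lemma follows.
\end{proof}

\begin{lem}
\label{lem:commutator}
Put $h=f_1-f_2\in V$. For $e\in F$, put $\lambda_e(g)=g(e)/f_1(e)$ and $r_e=f_2(e)/f_1(e)$. Then for all $e,e'\in F$,
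\[
(r_er_{e'})^{-1}\,h\otimes\bigl(\lambda_e(h)\lambda_{e'}-\lambda_{e'}(h)\lambda_e\bigr)\in\sN\cap\fg.
\]
\end{lem}
\begin{proof}
For $g\in V$ we can write $g-\lambda_e(g)f_1=(t-e)g'$ with $g'\in V$. Then $m_1(t-e)g'=g$ and $m_2(t-e)g'=g-\lambda_e(g)h$. So $\Gamma$ contains
\begin{equation}
\label{eq:tau}
\tau_e:=m_2(t-e)\,m_1(t-e)^{-1}=1-h\otimes\lambda_e,
\end{equation}
and $\tau_e(h)=r_eh$. We have
\[
\tau_e\tau_{e'}-\tau_{e'}\tau_e=h\otimes\bigl(\lambda_e(h)\lambda_{e'}-\lambda_{e'}(h)\lambda_e\bigr).
\]
Thus the endomorphism in the statement equals $(\tau_{e'}\tau_e)^{-1}\tau_e\tau_{e'}-1$. It kills $h$, so its trace is $0$.
\end{proof}

\subsection{The trace ring}
Let $W=\fsl(V)/(\fsl(V)\cap F\cdot1)$, and let $n=\dim W$. The group $\Gamma$ acts on $W$ by conjugation. Let $\sE\subseteq\End(W)$ be the additive group generated by the operators $\Ad\gamma$, $\gamma\in\Gamma$. It is a subring. Let $A\subseteq F$ be the subring generated by the coefficients of the characteristic polynomials of all the $F$-linear maps
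\[
\Phi_{y,z}\colon\End(W)\to\End(W),\quad x\mapsto yxz\qquad(y,z\in\sE).
\]
Taking the trace of $\Phi_{y,z}$, we see that
\begin{equation}
\label{eq:traces}
\tr(y)\tr(z)\in A\quad\text{for all }y,z\in\sE.
\end{equation}

\begin{lem}
\label{lem:balanced}
Every valuation $v$ of $\bar F$ with $A\subseteq O_v$ is balanced.
\end{lem}
\begin{proof}
Let $\gamma\in\Gamma$. A ratio of two eigenvalues of $\gamma$ is either $1$ or an eigenvalue of $\Ad\gamma$ on $W$. In the latter case it is an eigenvalue of $\Phi_{\Ad\gamma,1}$. So all these ratios are integral over $A$, and all eigenvalues of $\gamma$ have the same valuation.

Taking $\gamma=m_i(g)$, we see that $v(g(\beta))$ is the same for all roots $\beta$ of $f_i$. The element $m_1(g)^{-1}m_2(g)$ fixes the vector $1$, so its determinant has valuation $0$. Hence the values for $i=1$ and $i=2$ agree.
\end{proof}

Let $v$ be such a valuation. Replacing the variable $t$ by a scalar multiple changes none of $V$, $K_i$, $\Gamma$, $\fg$, $A$. So, while working at $v$, we may assume that $f_1,f_2\in O_v[t]$ have distinct irreducible reductions. These are separable because $\kappa_v$ is perfect. Put $V_v=V\cap O_v[t]$. For both ring structures $V_v=O_v[t]/(f_i)$, the primitive polynomials are the units, and every element of $K_i^\times$ is a scalar times a unit. It follows that $V_v$ is the integral closure of $O_v$ in $K_1$, that $\Tr(V_v)=O_v$, and that
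\begin{equation}
\label{eq:bounded}
\Gamma\subseteq F^\times\cdot\GL(V_v).
\end{equation}
The image $W_v$ of $\fsl(V_v)$ in $W$ is a free $O_v$-module of rank $n$. By \eqref{eq:bounded} we have $\sE\subseteq\End(W_v)$, and also $\fg\subseteq\fsl(V_v)$, because transvections have determinant $1$. We set
\[
\fg'=\sum_{\gamma\in\Gamma}(\Ad\gamma-1)\fg\subseteq\fg.
\]

\begin{lem}
\label{lem:local}
Let $v$ be a valuation of $\bar F$ with $A\subseteq O_v$.
\begin{enumerate}
\item For every primitive $u\in V_v$ there are $O_v$-linear forms $\mu_1,\ldots,\mu_{d-1}$ on $V_v$ such that $u\otimes\mu_i\in\sN\cap\fg$, and such that $\bar\mu_1,\ldots,\bar\mu_{d-1}$ form a basis of the annihilator of $\bar u$.
\item The $O_v$-module $\End(W_v)$ is generated by $\sE$.
\item The $O_v$-module $\fsl(V_v)$ is generated by $\fg'$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The polynomial $h=f_1-f_2$ is primitive. Choose distinct $e_0,\ldots,e_{d-1}\in k$ with $\bar h(e_0)\neq0$. All the $f_i(e_j)$ are units, and the reductions of the $\lambda_{e_j}$ are linearly independent. So Lemma~\ref{lem:commutator}, applied to the pairs $(e_0,e_j)$, gives the assertion for $u=h$. For general $u$ we conjugate by $m_1(u)m_1(h)^{-1}$.

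(2) Let $\Omega$ be an algebraic closure of $\kappa_v$, and let $\bar\Gamma\subseteq\GL(V_v\otimes\Omega)=\GL_d(\Omega)$ be the reduction of $\Gamma\cap\GL(V_v)$. We claim that $\bar\Gamma$ is Zariski dense. Since $\kappa_v$ is infinite, its closure contains the maximal tori $T_i=(\Omega[t]/(\bar f_i))^\times$, and hence the closed connected subgroup $P$ which they generate.

A non-zero $P$-stable subspace is spanned by some of the $T_1$-eigenvectors $L_\beta=\bar f_1/(t-\beta)$, where $\beta$ runs over the roots of $\bar f_1$. For $e\in k$, formula \eqref{eq:tau} gives $\bar\tau_e(L_\beta)=L_\beta-(e-\beta)^{-1}\bar h$, so the subspace contains $\bar h$. Now $\bar h(\beta)=-\bar f_2(\beta)\neq0$ for every $\beta$, so every $L_\beta$ occurs in $\bar h$. Thus $P$ acts irreducibly, and in particular it is reductive. A connected reductive subgroup of $\GL_d$ containing the diagonal torus is, after a permutation of the basis, a full block diagonal group. Therefore $P=\GL_d(\Omega)$, which proves the claim.

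The quotient of $\fsl_d$ by its scalar matrices is an irreducible representation of $\GL_d$ in every characteristic. So $\bar\Gamma$ acts irreducibly on $W_v\otimes\Omega$, and (2) follows from Burnside's theorem and Nakayama's lemma.

(3) The nilpotent matrices of rank $1$ form one conjugacy class, and they span $\fsl_d(\Omega)$. The $\Omega$-span of the reduction of $\fg$ is $\GL_d(\Omega)$-stable by the claim, so by (1) it is $\fsl_d(\Omega)$. By the claim again, the $\Omega$-span of the reduction of $\fg'$ contains $(\Ad\gamma-1)\fsl_d(\Omega)$ for all $\gamma\in\GL_d(\Omega)$. It therefore contains every nilpotent matrix of rank $1$, since such a matrix is conjugate to all its non-zero multiples. We conclude by Nakayama's lemma.
\end{proof}

For each maximal ideal $\fm$ of $A$ we now choose a valuation $v(\fm)$ of $\bar F$ whose ring $O_{v(\fm)}$ dominates $A_\fm$. An element of $A_\fm$ is then invertible in $A_\fm$ as soon as it is invertible in $O_{v(\fm)}$.

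\begin{lem}
\label{lem:scalars}
The ring $\sE$ contains $A\cdot1$, and $\fg'$ is an $A$-module.
\end{lem}
\begin{proof}
Put $m=n^2$, and consider the Capelli polynomial
\[
C(x;y)=\sum_{\sigma\in S_m}{\rm sgn}(\sigma)\,y_0x_{\sigma(1)}y_1x_{\sigma(2)}\cdots x_{\sigma(m)}y_m.
\]
It does not vanish identically on $n\times n$ matrices over any field: take the $x_i$ to be all the matrix units, and the $y_i$ to be matrix units such that only the term $\sigma=1$ survives. Let $\fc\subseteq\sE$ be the additive group generated by the values of $C$ on $\sE$. It is a two-sided ideal of $\sE$.

Since $C$ is alternating in $m=\dim\End(W)$ variables, for $\Phi=\Phi_{y,z}$ and an indeterminate $s$ we have
\[
C\bigl((1+s\Phi)x_1,\ldots,(1+s\Phi)x_m;y_0,\ldots,y_m\bigr)=\det(1+s\Phi)\,C(x_1,\ldots,x_m;y_0,\ldots,y_m).
\]
Comparing coefficients of the powers of $s$, we see that $\fc$ is an $A$-module.

Let $\fm$ be a maximal ideal of $A$, and let $v=v(\fm)$. By Lemma~\ref{lem:local}(2) there is a basis $z_1,\ldots,z_m$ of $\End(W_v)$ contained in $\sE$. The determinant $\delta=\det(\tr(z_iz_j))$ is a unit of $O_v$, and $\delta^2\in A$ by \eqref{eq:traces}. By Cramer's rule and \eqref{eq:traces}, the coordinates of any element of $\sE$ in this basis lie in $\delta^{-2}A\subseteq A_\fm$. So the algebra $B=A_\fm\sE$ is free over $A_\fm$ with basis $z_1,\ldots,z_m$, and $(B/\fm B)\otimes_{A/\fm}\kappa_v$ is the algebra of $n\times n$ matrices over $\kappa_v$. Hence $B/\fm B$ is simple, and $C$ does not vanish on it. The ideal $A_\fm\fc$ of $B$ therefore maps onto $B/\fm B$, and by Nakayama's lemma it contains $1$.

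Thus the ideal $\{a\in A\mid a\cdot1\in\fc\}$ lies in no maximal ideal, and $A\cdot1\subseteq\fc\subseteq\sE$.

Now let $a\in A$ and $X\in\fg$. By what we have shown, $aX$ differs from some $X'\in\fg$ by a scalar matrix. Then $a(\Ad\gamma-1)X=(\Ad\gamma-1)X'\in\fg'$ for all $\gamma\in\Gamma$.
\end{proof}

\begin{lem}
\label{lem:Prufer}
For every maximal ideal $\fm$ of $A$ we have $A_\fm=O_{v(\fm)}$.
\end{lem}
\begin{proof}
Let $X,Y\in\sN\cap\fg$, and put $s=\tr(XY)$. By Lemma~\ref{lem:add}, the element $\gamma=(1+X)(1+Y)$ lies in $\Gamma$. Both $\gamma$ and $\gamma^{-1}$ have trace $d+s$. So the trace of $\Ad\gamma-1$ on $W$, which equals its trace on $\End(V)$, is $2ds+s^2$. Replacing $Y$ by $-Y$ we obtain $-2ds+s^2$. Whether $\ell$ is odd or $\ell=2$, it follows that $s^2\in\tr(\sE)$.

Put $v=v(\fm)$. If $X_1,X_2,Y\in\sN\cap\fg$ and $\tr(X_2Y)\in O_v^\times$, then by \eqref{eq:traces}
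\begin{equation}
\label{eq:ratio}
\left(\frac{\tr(X_1Y)}{\tr(X_2Y)}\right)^2=\frac{\tr(X_1Y)^2\tr(X_2Y)^2}{\tr(X_2Y)^4}\in A_\fm.
\end{equation}
Let $x\in O_v$. We show that $x^4\in A_\fm$.

{\bf Case 1:} $d\geq3$. By Lemma~\ref{lem:local}(1) we can choose $X_i=h\otimes\mu_i\in\sN\cap\fg$, $i=1,2$, with $\bar\mu_1,\bar\mu_2$ independent. Choose $u\in V_v$ with $\mu_1(u)=x$ and $\mu_2(u)=1$. Then $\bar u$ and $\bar h$ are independent, so there is $Y=u\otimes\mu\in\sN\cap\fg$ with $\mu(h)\in O_v^\times$. We have $\tr(X_iY)=\mu_i(u)\mu(h)$, and \eqref{eq:ratio} gives $x^2\in A_\fm$.

{\bf Case 2:} $d=2$. Fix a basis $u_1,u_2$ of $V_v$. By Lemma~\ref{lem:local}(1), for each primitive $u$ there is $\epsilon_u\in O_v^\times$ with $Y_u:=\epsilon_u\,u\otimes\det(u,\cdot)\in\sN\cap\fg$. We have $\tr(Y_uY_{u'})=-\epsilon_u\epsilon_{u'}\det(u,u')^2$. Taking $X_i=Y_{u_i}$ and $Y=Y_{u_1+xu_2}$ in \eqref{eq:ratio}, we get $\epsilon x^4\in A_\fm$, where $\epsilon=(\epsilon_{u_1}/\epsilon_{u_2})^2$ does not depend on $x$. The case $x=1$ shows that $\epsilon\in A_\fm^\times$. So $x^4\in A_\fm$.

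If $\ell=2$, every element of $O_v$ is a fourth power in $O_v$, and we are done. If $\ell$ is odd, then $A_\fm$ contains $k$ and all the elements $(x+c)^4$, $c\in k$. By interpolation it contains the coefficient $4x$ of $c^3$, and hence $x$.
\end{proof}

\subsection{The vanishing of common characters}
By Lemma~\ref{lem:Prufer}, $A$ is an intersection of valuation rings of $F$. In particular $A$ contains $k$ and is closed under taking $\ell$th roots. Let $\sL$ be the integral closure of $A$ in $K_1$. Integral closure commutes with localization, so $\sL_\fm=V_{v(\fm)}$ for every $\fm$.

\begin{prop}
\label{prop:transvections}
If $X\in\sN$ and $X\sL\subseteq\sL$, then $1+X\in\Gamma$.
\end{prop}
\begin{proof}
By Lemmas~\ref{lem:local}(3), \ref{lem:scalars} and \ref{lem:Prufer}, $\fg'$ is an $A$-submodule of $\fsl(V)$ whose localization at each $\fm$ is $\fsl(V_{v(\fm)})$. The endomorphism $X$ lies in all these localizations, so $X\in\fg'\subseteq\fg$. Now apply Lemma~\ref{lem:add}.
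\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tori}]
For $\gamma\in\Gamma$ the function $\chi\circ\gamma-\chi$ is constant, since this is true for the generators. These constants define a homomorphism $\Gamma\to\F_p$. A transvection has order $\ell\neq p$, so every transvection in $\Gamma$ preserves $\chi$.

Let $y\in K_1^\times$, and put $z=y^d/\Nm(y)$. Then $\chi(z)=d\chi(y)$, and we must show that $\chi(z)=0$. Since $\Nm(z)=1$, the element $z$ is primitive at every $v(\fm)$, so $z\in\sL$.

We have $\Tr(\sL)=A$, because this holds locally. Choose $\theta_0\in\sL$ with $\Tr\theta_0=1$, and put
\[
c=\Tr(\theta_0z)\in A,\qquad z_0=z-c,\qquad\fa=\Tr(z_0\sL).
\]
Then $\fa$ is an ideal of $A$, and $\Tr(\theta_0z_0)=0$. At each $\fm$ the element $z_0$ is a scalar times a unit, so $z_0\sL_\fm=\fa\sL_\fm$. It follows that
\begin{equation}
\label{eq:norm}
\Nm(b+z_0)\equiv b^d\pmod\fa\quad\text{for all }b\in A.
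\end{equation}
In particular $c^d\equiv1\pmod\fa$. So the image of $k[c]$ in $A/\fa$ is a finite-dimensional $k$-algebra, in which $c$ is a unit. Such a unit has roots of every order prime to $\ell$. As $A$ is closed under $\ell$th roots, we find $b\in A$ with $b^d\equiv c\pmod\fa$.

Put $\epsilon=\Nm(b+z_0)$. By \eqref{eq:norm} we have $\epsilon\equiv c\pmod\fa$. We claim that $\epsilon\in A^\times$. If $\fm\supseteq\fa$, then $\epsilon\notin\fm$ because $c^d\equiv1$. If $\fm\not\supseteq\fa$, then the reduction $\bar z_0$ at $v(\fm)$ is non-zero. It does not lie in $\kappa_{v(\fm)}$, because $\Tr(\theta_0z_0)=0$ and $\Tr\theta_0=1$. So $b+z_0$ is primitive, and again $\epsilon\notin\fm$. This proves the claim.

Write $\epsilon-c=\Tr(\theta_1z_0)$ with $\theta_1\in\sL$, and put $\theta=\theta_0+\theta_1-\Tr(\theta_1)\theta_0\in\sL$. Then $\Tr\theta=1$ and $\Tr(\theta z)=\epsilon$. Hence the endomorphism
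\[
X(g)=\Tr(\theta g)\,(\epsilon^{-1}z-1)
\]
lies in $\sN$ and preserves $\sL$. By Proposition~\ref{prop:transvections} we have $1+X\in\Gamma$. Since $(1+X)(1)=\epsilon^{-1}z$, we obtain $\chi(z)=\chi(\epsilon^{-1}z)=\chi(1)=0$.
\end{proof}

\section{The cohomology of a cyclic extension}
\subsection{Frobenius twists}
In this subsection $F$ is perfect. Let $E=F(\alpha)$, where $\alpha^p\in F^\times$ and $[E:F]=p$. Choose a power $q>1$ of $\ell$ with $q\equiv1\pmod p$, and put $b=\alpha^{q-1}\in F^\times$. The map
\[
\psi\colon F[t]\to F[t],\qquad\sum g_it^i\mapsto\sum g_i^q(bt)^i,
\]
is a ring automorphism which preserves degrees. For $g\in F[t]$ and $x\in\bar F$ we have
\begin{equation}
\label{eq:psi}
(\psi g)(x^q/b)=g(x)^q,\qquad\text{and in particular}\qquad(\psi g)(\alpha)=g(\alpha)^q.
\end{equation}

\begin{prop}
\label{prop:separated}
Let $f\in F[t]$ be monic and irreducible of degree $d$, with $2\leq d<p$. Then the pair $f_1=f$, $f_2=b^{-d}\psi f$ is separated.
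\end{prop}
\begin{proof}
The polynomial $f_2$ is monic and irreducible, and its roots are the elements $\beta^q/b$, where $\beta$ runs over the roots of $f$. Let $v$ be balanced, and fix a root $\beta$ of $f$.

Taking $g=t$, we get $v(\beta)=qv(\beta)-(q-1)v(\alpha)$, so $v(\beta)=v(\alpha)$. Thus both $dv(\alpha)=v(f(0))$ and $pv(\alpha)$ lie in $v(F^\times)$. Since $d$ is prime to $p$, we have $v(\alpha)=v(c)$ for some $c\in F^\times$. We replace $\alpha$ by $\alpha/c$ and take $t/c$ as the new variable, which does not change the automorphism $\psi$. Now $\alpha$, $b$ and all roots of $f_1f_2$ have valuation $0$. So $f_1,f_2\in O_v[t]$. Moreover $\psi$ preserves primitive polynomials and induces an automorphism of $\kappa_v[t]$.

We first show that $\bar f$ is separable. Let $\delta\geq0$ be the valuation of the discriminant of $f$, and suppose that $\delta>0$. Let $g\in V$ be primitive. In the interpolation formula
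\[
g=\sum_{f(\beta')=0}\frac{g(\beta')}{f'(\beta')}\cdot\frac{f}{t-\beta'}
\]
we have $v(g(\beta'))=v(g(\beta))$ and $v(f'(\beta'))\leq\delta$. Hence $0\leq v(g(\beta))\leq\delta$. On the other hand, since $v$ is balanced, \eqref{eq:psi} gives
\[
v((\psi g)(\beta))=v((\psi g)(\beta^q/b))=q\,v(g(\beta)).
\]
Applying the bound to $\psi^jg$, we get $q^jv(g(\beta))\leq\delta$ for all $j\geq0$. So $v(g(\beta))$ belongs to the convex subgroup
\[
\Delta=\{\xi\in v(\bar F^\times)\mid j|\xi|<\delta\text{ for all }j\geq1\}.
\]
Let $v'$ be the coarsening of $v$ with value group $v(\bar F^\times)/\Delta$. A polynomial $g\in V$ which is primitive for $v'$ is a unit of $O_{v'}$ times a polynomial which is primitive for $v$. Therefore $v'(g(\beta))=0$ for all such $g$. This means that the residue of $\beta$ has degree $d$ over $\kappa_{v'}$, so the reduction of $f$ at $v'$ is irreducible. But its discriminant is zero, as $\delta\notin\Delta$. This is impossible because $\kappa_{v'}$ is perfect. Hence $\delta=0$.

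Next we show that $\bar f$ is irreducible. Otherwise the minimal polynomial of $\bar\beta$ over $\kappa_v$ lifts to some $g\in V$. Then $v(g(\beta'))=v(g(\beta))>0$ for all roots $\beta'$ of $f$. So $\bar g$ has $d$ distinct roots, which is absurd. Since $\psi$ induces an automorphism of $\kappa_v[t]$, the polynomial $\bar f_2$ is irreducible too.

Finally suppose that $\bar f_1=\bar f_2$. Since $(x^q/b)/\alpha=(x/\alpha)^q$, the finite set of the elements $x/\bar\alpha$, with $x$ a root of $\bar f$, is stable under taking $q$th powers. So $\bar\beta/\bar\alpha$ is algebraic over $\F_\ell$, and lies in $k^\times$. Then $\kappa_v(\bar\beta)=\kappa_v(\bar\alpha)$ has degree $1$ or $p$ over $\kappa_v$. This contradicts $2\leq d<p$.
\end{proof}

\subsection{Generators}
We no longer assume that $F$ is perfect.

\begin{thm}
\label{thm:cyclic}
Let $F$ be a field containing $\overline{\F}_\ell$, and let $E/F$ be a cyclic extension of degree $p$. Then for every $n\geq1$, the group $H^n(E)$ is generated by the products $\res(\xi)\cup\eta$ with $\xi\in H^{n-1}(F)$ and $\eta\in H^1(E)$.
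\end{thm}
\begin{proof}
Passing to the perfect closure changes no Galois group, so we may assume that $F$ is perfect. We use the notation of the previous subsection. Since $H^\bullet(E)$ is generated in degree $1$, it is enough to treat $n=2$. So let $w\colon K_2(E)\to\F_p$ be a homomorphism which kills all symbols with an entry in $F^\times$. We must show that $w=0$.

For rational functions $g,g'$ which are defined and non-zero at $\alpha$, we write $w(g,g')=w(\{g(\alpha),g'(\alpha)\})$. We prove by induction on $d<p$ that $w(g,g')=0$ for all non-zero polynomials $g,g'$ of degree at most $d$. The case $d=p-1$ is what we need, and the case $d=0$ holds by assumption. Let $d\geq1$, and let $V$ be the space of polynomials of degree less than $d$.

Let $f$ be monic of degree $d$. We claim that $\chi(g):=w(f,g)$ vanishes for all non-zero $g\in V$. This holds by assumption if $d=1$, and by induction if $f$ is reducible. So let $f$ be irreducible, with $d\geq2$. For non-zero $g,g'\in V$, write $gg'=r+sf$ with $r,s\in V$. Then $r\neq0$. If $s\neq0$, the Steinberg relation and the induction hypothesis give
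\[
0=w\Bigl(\frac{sf}{gg'},\frac{r}{gg'}\Bigr)=w\Bigl(f,\frac{r}{gg'}\Bigr).
\]
So $\chi(r)=\chi(g)+\chi(g')$, and this is also true if $s=0$. Thus $\chi$ is a character of $(F[t]/(f))^\times$.

The same argument applies to $f_2=b^{-d}\psi f$. By \eqref{eq:psi} we have $f_2(\alpha)=b^{-d}f(\alpha)^q$, and therefore
\[
w(f_2,g)=q\,w(f,g)=\chi(g).
\]
Hence $\chi$ is a common character for the pair $(f,f_2)$, and it vanishes on $F^\times$. By Proposition~\ref{prop:separated} and Theorem~\ref{thm:tori} we have $d\chi=0$. Since $d<p$, the claim follows.

It remains to consider two monic polynomials $f,g$ of degree $d$. We have $w(f,f)=w(f,-1)=0$. If $f\neq g$, then $f-g\in V$, and the claim gives
\[
0=w\Bigl(\frac gf,\frac{f-g}{f}\Bigr)=-w(g,f).
\]
This completes the induction.
\end{proof}

\begin{cor}
Let $F$ be a field containing $\overline{\F}_\ell$. Then the annihilator in $H^\bullet(F)$ of any non-zero $\chi\in H^1(F)$ is generated, as an ideal, by elements of degree $1$.
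\end{cor}
\begin{proof}
Let $E/F$ be the cyclic extension defined by $\chi$. It is a consequence of the norm residue theorem that the sequences
\[
H^n(E)\xrightarrow{\cores}H^n(F)\xrightarrow{\cup\chi}H^{n+1}(F)
\]
are exact (see \cite{LMS}). By Theorem~\ref{thm:cyclic} and the projection formula, the image of $\cores$ is the ideal generated by $\cores H^1(E)$.
\end{proof}

\section{Koszulity}
\subsection{A result on graded algebras}
Let $H=\F_p\oplus H^1\oplus H^2\oplus\cdots$ be a graded-commutative algebra, whose components may have infinite dimension. We call an ideal {\it linear} if it is generated by a subspace of $H^1$. The algebra $H$ is {\it Koszul} if $\Tor^H_{i,j}(\F_p,\F_p)=0$ for $i\neq j$, where $j$ is the internal degree. It is {\it universally Koszul} if it is generated by $H^1$ and
\[
\Tor^H_{i,j}(H/I,\F_p)=0\quad\text{for all }i\neq j\text{ and all linear ideals }I.
\]
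Taking $I$ to be the ideal generated by $H^1$, we see that a universally Koszul algebra is Koszul. For $\chi\in H^1$ we put $\chi^\perp=\{\eta\in H^1\mid\chi\eta=0\}$.

The next lemma is an instance of A.~Conca's criterion by colon ideals \cite{Co,MPPT}. We include the proof because our algebras are not finitely generated.

\begin{lem}
\label{lem:Koszul}
Assume that $H^n=0$ for $n\geq3$, and that $H^2=\chi^\perp\cdot H^1$ for every $\chi\in H^1$. Then $H$ is universally Koszul.
\end{lem}
\begin{proof}
The case $\chi=0$ shows that $H$ is generated by $H^1$. Let $I$ be a linear ideal, and let $\chi\in H^1\setminus I$. The graded ideal $J=\{x\in H\mid\chi x\in I\}$ is zero in degree $0$ and contains $\chi^\perp$. So its part of degree $1$ generates all of $H^2$, and $J$ is linear. Multiplication by $\chi$ gives an exact sequence of graded right modules
\[
0\to(H/J)(-1)\to H/I\to H/(I+\chi H)\to0,
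\]
and hence exact sequences
\begin{equation}
\label{eq:Tor}
\Tor^H_{i,j}(H/I,\F_p)\to\Tor^H_{i,j}(H/(I+\chi H),\F_p)\to\Tor^H_{i-1,j-1}(H/J,\F_p).
\end{equation}

We prove the required vanishing by induction on $i$, for all linear ideals at once. It is clear for $i=0$. Let $i\geq1$ and $j\neq i$. The vanishing holds for the zero ideal, and the last term of \eqref{eq:Tor} is zero by the induction hypothesis. Adding one generator at a time, we obtain the vanishing for all finitely generated linear ideals. The general case follows because $\Tor$ commutes with filtered direct limits.
\end{proof}

\subsection{The main results}
\begin{thm}
\label{thm:main}
Let $\ell\neq p$ be primes, and let $F$ be a field containing $\overline{\F}_\ell$ such that $H^3(F,\F_p)=0$. Then $H^\bullet(F,\F_p)$ is universally Koszul. In particular it is Koszul.
\end{thm}
\begin{proof}
The pro-$p$-group $G_F(p)$ has cohomological dimension at most $2$. So $H^n(F)=0$ for $n\geq3$, and the corestriction from any open subgroup of $G_F(p)$ is surjective on $H^2$ (see \cite[Chapter I, \S3.3, Lemma 4]{Se}).

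We check the hypothesis of Lemma~\ref{lem:Koszul}. For $\chi=0$ it follows from the norm residue theorem. Let $\chi\neq0$, and let $E/F$ be the corresponding cyclic extension. By Theorem~\ref{thm:cyclic} and the projection formula,
\[
H^2(F)=\cores H^2(E)=H^1(F)\cdot\cores H^1(E).
\]
For $\eta\in H^1(E)$ we have $\chi\cup\cores\eta=\cores(\res\chi\cup\eta)=0$. So $\cores H^1(E)\subseteq\chi^\perp$, as required.
\end{proof}

\begin{cor}
Let $F$ be a field of transcendence degree at most $2$ over an algebraically closed field of characteristic $\ell>0$. Then $H^\bullet(F,\F_p)$ is universally Koszul for every prime $p\neq\ell$.
\end{cor}
\begin{proof}
Such a field has cohomological dimension at most $2$ (see \cite[Chapter II, \S4.2]{Se}).
\end{proof}

\begin{rmk}
Theorem~\ref{thm:main}, applied to principal ideals, shows that $\chi\cdot H^\bullet(F)$ is a Koszul module for every $\chi\in H^1(F)$. This is Module Koszulity Conjecture 2 of \cite{Po} for the fields in the theorem.
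\end{rmk}

We now pass from the cohomology to the group $G=G_F(p)$. Let $I^n$ be the closed $n$th power of the augmentation ideal of $\F_p[[G]]$, and let $C_n$ be the continuous dual of $I^n/I^{n+1}$. Then $C=\bigoplus_nC_n$ is the graded coalgebra dual to ${\rm gr}\,\F_p[[G]]=\bigoplus_nI^n/I^{n+1}$. We regard elements of $H^1(F)^{\otimes n}$ as functions on $G^n$, and we embed $C_n$ in $H^1(F)^{\otimes n}$ by sending $\varphi$ to the function
\[
(\sigma_1,\ldots,\sigma_n)\mapsto\varphi\bigl((\sigma_1-1)\cdots(\sigma_n-1)\bigr).
\]
Let $R$ be the kernel of the cup product $H^1(F)\otimes H^1(F)\to H^2(F)$.

\begin{thm}
\label{thm:dual}
Let $F$ be as in Theorem~\ref{thm:main}. Then the coalgebra $C$ is Koszul, and for all $n\geq2$,
\[
C_n=\bigcap_{i=0}^{n-2}H^1(F)^{\otimes i}\otimes R\otimes H^1(F)^{\otimes(n-2-i)}.
\]
In other words, ${\rm gr}\,\F_p[[G_F(p)]]$ is the profinite quadratic dual of $H^\bullet(F,\F_p)$.
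\end{thm}
\begin{proof}
We use the following result of Positselski and Vishik \cite[Main Theorem and its proof]{PV}. If the cohomology algebra of a nilpotent augmented coalgebra is Koszul, then the graded coalgebra attached to its augmentation filtration is quadratic and Koszul. We apply this to the coalgebra of locally constant functions $G\to\F_p$. Its cohomology is $H^\bullet(F)$, which is Koszul by Theorem~\ref{thm:main}, and the associated graded coalgebra is $C$.

Since $C$ is quadratic, the formula holds with $C_2$ in place of $R$. The coboundary of a locally constant function $\varphi$ with $\varphi(1)=0$ is $(\sigma,\tau)\mapsto-\varphi((\sigma-1)(\tau-1))$. If this coboundary lies in $H^1(F)^{\otimes2}$, then it is additive in each variable, so $\varphi$ kills $I^3$. Hence $C_2=R$.
\end{proof}

Theorem~\ref{thm:dual} answers, for these fields, the questions on the Koszulity and the quadratic duality of the graded group algebra which are studied in \cite{MPQT1} for finitely generated groups.

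\section{Unipotent representations}
Let $n\geq2$. By a {\it block representation of length $n$} of $G$ we mean a continuous representation $\rho$ by block upper-triangular matrices over $\F_p$ with $n+1$ diagonal blocks, all of them identity matrices, the first and the last being of size $1$. We denote its blocks by $\rho_{ij}$. Its {\it leading term} is the element of $H^1(G,\F_p)^{\otimes n}$ given by
\[
(\sigma_1,\ldots,\sigma_n)\mapsto\rho_{12}(\sigma_1)\rho_{23}(\sigma_2)\cdots\rho_{n,n+1}(\sigma_n).
\]
If all blocks have size $1$, then $\rho$ is a homomorphism to the group $\U_{n+1}(\F_p)$ of upper-triangular unipotent matrices, and the leading term is the tensor product of its near-diagonal characters.

\begin{cor}
\label{cor:unipotent}
Let $F$ be as in Theorem~\ref{thm:main}, and let $\omega\in H^1(F)^{\otimes n}$. Then $\omega$ is the leading term of a block representation of $G_F(p)$ of length $n$ if and only if it is killed by each of the $n-1$ maps which take the cup product of two adjacent factors. In particular $\chi_1\otimes\cdots\otimes\chi_n$ is such a leading term whenever $\chi_i\cup\chi_{i+1}=0$ for all $i$.
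\end{cor}
\begin{proof}
By Theorem~\ref{thm:dual} we have to show that the leading terms are exactly the elements of $C_n$. If $\rho$ is a block representation of length $n$, then its upper right entry defines a linear form on $\F_p[[G]]$ which kills $I^{n+1}$. The restriction of this form to $I^n$ is the leading term of $\rho$.

Conversely, let $\omega\in C_n$. If $\omega=0$ we take a trivial representation. Otherwise we extend $\omega$ to a continuous linear form $\varphi$ on $\F_p[[G]]$ which kills $I^{n+1}$. It factors through $\F_p[P]$ for some finite quotient $P$ of $G$. Let $J$ be the augmentation ideal of $\F_p[P]$, and put $M=\F_p[P]/(J^n\cap\ker\varphi)$. The group $G$ acts trivially on the successive quotients of the filtration
\[
0\subset J^nM\subset\cdots\subset JM\subset M.
\]
Both $J^nM$ and $M/JM$ have dimension $1$, and they are identified with $\F_p$ by $\varphi$ and by the augmentation respectively. In a basis adapted to this filtration and to these identifications, $M$ is a block representation with leading term $\omega$.
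\end{proof}

Thus the obstructions to the question of \cite{MT} disappear, over these fields, once the inner blocks are allowed to be large.

In Section 4 the hypothesis on the characteristic entered only through Theorem~\ref{thm:cyclic}. A positive answer to the following question would therefore give all the results of the last two sections for complex surfaces.

\begin{question}
Let $K$ be the function field of a complex surface, and let $L/K$ be cyclic of prime degree $p\geq5$. Is $K_2(L)/p$ generated by symbols with one entry in $K$?
\end{question}

\begin{thebibliography}{MPQT2}
\bibitem[BT]{BT} H. Bass and J. Tate, {\it The Milnor ring of a global field}, in: Algebraic $K$-theory II, Lecture Notes in Math. 342, Springer, 1973, 349--446.
\bibitem[Be]{Be} K. J. Becher, {\it Milnor $K$-groups and finite field extensions}, $K$-Theory 27 (2002), 245--252.
\bibitem[Co]{Co} A. Conca, {\it Universally Koszul algebras}, Math. Ann. 317 (2000), 329--346.
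\bibitem[Cx]{Cx} {\it Counterexamples to the Massey Vanishing Conjecture for odd primes}, preprint, arXiv:2612.45703.
\bibitem[Dw]{Dw} W. G. Dwyer, {\it Homology, Massey products and maps between groups}, J. Pure Appl. Algebra 6 (1975), 177--190.
\bibitem[GMT]{GMT} P. Guillot, J. Min\'a\v{c} and A. Topaz, {\it Four-fold Massey products in Galois cohomology}, with an appendix by O. Wittenberg, Compos. Math. 154 (2018), 1921--1959.
\bibitem[HW]{HW} Y. Harpaz and O. Wittenberg, {\it The Massey vanishing conjecture for number fields}, Duke Math. J. 172 (2023), 1--41.
\bibitem[LMS]{LMS} N. Lemire, J. Min\'a\v{c} and J. Swallow, {\it Galois module structure of Galois cohomology and partial Euler--Poincar\'e characteristics}, J. Reine Angew. Math. 613 (2007), 147--173.
\bibitem[MSc]{MSc} A. Merkurjev and F. Scavia, {\it Non-formality of Galois cohomology modulo all primes}, arXiv:2309.17004.
\bibitem[MS]{MS} A. S. Merkurjev and A. A. Suslin, {\it $K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism}, Izv. Akad. Nauk SSSR Ser. Mat. 46 (1982), 1011--1046.
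\bibitem[Mi]{Mi} J. Milnor, {\it Algebraic $K$-theory and quadratic forms}, Invent. Math. 9 (1970), 318--344.
\bibitem[MPPT]{MPPT} J. Min\'a\v{c}, M. Palaisti, F. W. Pasini and N. D. T\^an, {\it Enhanced Koszul properties in Galois cohomology}, Res. Math. Sci. 7 (2020), Paper 10.
\bibitem[MPQT1]{MPQT1} J. Min\'a\v{c}, F. W. Pasini, C. Quadrelli and N. D. T\^an, {\it Koszul algebras and quadratic duals in Galois cohomology}, Adv. Math. 380 (2021), Paper 107569.
\bibitem[MPQT2]{MPQT2} J. Min\'a\v{c}, F. W. Pasini, C. Quadrelli and N. D. T\^an, {\it Mild pro-$p$ groups and the Koszulity conjectures}, Expo. Math. 40 (2022), 432--455.
\bibitem[MT]{MT} J. Min\'a\v{c} and N. D. T\^an, {\it Counting Galois $\U_4(\F_p)$-extensions using Massey products}, arXiv:1408.2586.
\bibitem[Po]{Po} L. Positselski, {\it Galois cohomology of a number field is Koszul}, J. Number Theory 145 (2014), 126--152.
\bibitem[PV]{PV} L. Positselski and A. Vishik, {\it Koszul duality and Galois cohomology}, Math. Res. Lett. 2 (1995), 771--781.
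\bibitem[Ps]{Ps} P. Pstr\k{a}gowski, {\it The Elementary Type Conjecture is true}, preprint, arXiv:2612.34634.
\bibitem[Roq]{Roq} P. Roquette, {\it Principal ideal theorems for holomorphy rings in fields}, J. Reine Angew. Math. 262/263 (1973), 361--374.
\bibitem[Row]{Row} L. H. Rowen, {\it Polynomial identities in ring theory}, Academic Press, 1980.
\bibitem[Se]{Se} J.-P. Serre, {\it Galois cohomology}, Springer, 1997.
\bibitem[Vo]{Vo} V. Voevodsky, {\it On motivic cohomology with $\mathbb Z/l$-coefficients}, Ann. of Math. 174 (2011), 401--438.
\bibitem[We]{We} B. Weisfeiler, {\it Strong approximation for Zariski-dense subgroups of semi-simple algebraic groups}, Ann. of Math. 120 (1984), 271--315.
\end{thebibliography}
\end{document}
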